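\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\M}{\mathbf M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Weyl law for integral cycles in three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weyl law for the volume spectrum of one-cycles with integer coefficients in closed oriented Riemannian three-manifolds, with cohomology taken over any field. Integral cycles can carry a net flux of the same order as their length, which obstructs the gluing of local sweepouts. We show that this flux can be removed from the optimal sweepouts of a cube without changing the leading constant.
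\end{abstract}

\maketitle

\section{Introduction}

Min-max theory produces minimal submanifolds from the topology of the space of cycles, whose homotopy groups were computed by Almgren~\cite{Almgren}. The cup powers of a fundamental cohomology class of this space determine a sequence of min-max values $\omega_p$, which Gromov~\cite{Gromov88} proposed to treat as nonlinear eigenvalues. For mod $2$ cycles of dimension $k$ in an $n$-manifold $M$, Gromov~\cite{Gromov03} and Guth~\cite{Guth} showed that $\omega_p$ has order $p^{(n-k)/n}$, and Gromov conjectured the Weyl law
\begin{equation}\label{eq:mod2}
 \lim_{p\to\infty}p^{-(n-k)/n}\omega_p(M)=a_{n,k}\Vol(M)^{k/n}.
\end{equation}

For mod $2$ cycles this is now a theorem. Liokumovich-Marques-Neves~\cite{LMN} proved it in codimension one, and for Euclidean domains in higher codimension. Guth-Liokumovich~\cite{GL} treated one-cycles in three-manifolds, Staffa~\cite{Staffa} one-cycles in every dimension, and Wu~\cite{Wu} the remaining cases. De Rosa-Halavati~\cite{DRH} extended the codimension-one law to anisotropic energies.

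Much less is known for integer coefficients. Guth~\cite[Appendix 2]{Guth} observed that his lower bounds persist, and obtained matching upper bounds only for certain classes, using complex algebraic cycles. Codimension two is of particular interest, because there integral cycles describe the concentration of Abelian Higgs vortices~\cite{PS}. In dimension three, oriented one-cycles also underlie embedded contact homology, which has a Weyl law of its own~\cite{CGHR}. Shibata~\cite{Shibata} proved a Weyl law for Abelian Higgs widths of domains in $\R^4$, and recorded the Weyl law for integral cycles of codimension two as an open problem.

The obstacle is the following. Upper bounds in \eqref{eq:mod2} are proved by placing Euclidean sweepouts in small cells and joining their loose ends. Modulo $2$, nearby strands cancel and the cost of joining is of lower order. Oriented strands need not cancel. An optimal sweepout of a cube may contain cycles whose net flux through the faces is comparable to their length, and closing up such cycles changes the leading constant.

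In this paper we solve the problem in dimension three. Let $(M^3,g)$ be closed, connected, and oriented, and let $\cZ(M)$ be the space of null-homologous integral one-cycles with the flat topology. Fix a field $\F$, for instance $\mathbb Q$, and let $\lambda\in H^2(\cZ(M);\F)$ be the fundamental class. A \emph{$p$-sweepout} is a continuous map $\Phi$ from a finite complex to $\cZ(M)$ with $\Phi^*\lambda^p\ne0$ and with no concentration of mass, meaning that the mass of $\Phi(x)$ in balls of radius $r$ tends to zero uniformly as $r\to0$. We set
\[
 \omega_p(M)=\inf_\Phi\sup_x\M(\Phi(x)),
\]
where the infimum runs over all $p$-sweepouts.

\begin{thm}\label{thm:main}
For every field $\F$ there is a constant $a_\F\in(0,\infty)$ such that every closed connected oriented Riemannian three-manifold satisfies
\[
 \lim_{p\to\infty}p^{-2/3}\omega_p(M)=a_\F\Vol(M)^{1/3}.
\]
\end{thm}

The constant $a_\F$ is the corresponding limit for relative cycles in the cube $Q=(0,1)^3$, on which no boundary condition is imposed. The main step in the proof says that requiring zero macroscopic flux does not increase it.

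\begin{thm}\label{thm:flux}
Let $\delta>0$. For all large $p$ there is a compact family of relative integral cycles in $Q$ on which $\lambda^p\neq0$, such that each member can be completed, by adding a real current supported in $\de Q$, to a cycle of total mass at most $(a_\F+\delta)p^{2/3}$.
\end{thm}

Two limitations should be noted. We do not treat codimension two in ambient dimension four or more, because Lemma~\ref{lem:return} truncates a scalar potential. Also, although the cycles are integral, cohomology is taken over a field, because we use the K\"unneth formula.

\subsection{Organization and main ideas of the proof}

The argument has three parts.

\medskip
\noindent\textbf{Part 1: Gluing families of integral cycles.}
We lift cycles to circle-valued phases and parametrize them over the sphere of complex polynomials of degree at most $N$. Such a family is called a tower, and its mass is bounded in terms of the number of roots in the unit disk. Towers on different cells can be joined by assigning disjoint disks to the cells. Proposition~\ref{prop:glue} shows that the cost of gluing them is the cost of gluing with \emph{real} coefficients, up to an error $O(\sqrt N)$. Joins of sweepouts were used by Dey~\cite{Dey} and by De Rosa-Halavati~\cite{DRH}. Lemmas~\ref{lem:join} and~\ref{lem:switch} are circle-equivariant relatives of the join and long rectangle constructions of \cite{DRH}.

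\medskip
\noindent\textbf{Part 2: Removing the flux.}
Restrict an optimal sweepout of a huge cube to $Q$, and subtract a lower bound for the mass outside $Q$, as in the Euclidean argument of \cite{LMN}. We let this lower bound depend on the flux through $\de Q$. The result, Proposition~\ref{prop:core}, is a tower in $Q$ whose members have mass to spare whenever they carry flux. By convex duality, the spare mass pays for a return current around $Q$, at a price $W(J)$ per unit volume for the current $J$. The price that we can actually realize by towers is another function $D(J)$. Inserting the new tower at a maximum point of $D-W$ shows that this maximum is small.

\medskip
\noindent\textbf{Part 3: The Weyl law.}
We convert our compact families to continuous sweepouts, and tile $M$ with flux-free towers.

\subsection{Notation}
Cohomology is \v Cech cohomology with coefficients in $\F$, and $H_c$ denotes compact supports. We identify vector fields with real one-currents, and functions with currents of top dimension. The mass of $T$ is $\M(T)$, its mass measure is $\|T\|$, and its unit tangent is $\tau$. For a compactly supported measure $\nu$ in $\R^3$ with $\nu(1)=0$, we let $\Fill(\nu)$ be the least mass of a real current with boundary $\nu$. It equals the supremum of $\nu(v)$ over $1$-Lipschitz functions $v$. We use \cite{Federer} for standard facts about currents.

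\part{Gluing families of integral cycles}

\section{Preliminaries}

\subsection{Phases and the fundamental class}

Let $U$ be $M$ or an open convex polytope in $\R^3$. Boundaries of currents in $U$ are computed in $U$. Let $\cZ(U)$ consist of the currents $\de A$ of finite mass, where $A$ is an integer rectifiable two-current of finite mass. Sets of bounded mass carry the weak topology, which on $M$ is the flat topology, and $\{\M\le L\}$ is compact. For a polytope, $\cZ(U)$ contains all relative integral cycles, and one can choose $\M(A)\le c_U\M(\de A)$.

\begin{definition}
A \emph{phase} on $U$ is a pair $\xi=(j,u)$, where $j$ is a real two-current with $\M(j)+\M(\de j)<\infty$, and $u:U\to\R/\Z$ has a lift $\varphi\in BV(U)$ for which $j-\de\varphi$ is integer rectifiable. Its cycle is $\de j\in\cZ(U)$.
\end{definition}

The condition is local and does not depend on the lift. The model is a map $u$ that is smooth off a link, with $j$ dual to $du$. Phases are a version of the sparks of Harvey-Lawson-Zweck~\cite{HLZ}. We use weak convergence for $j$ and $L^1$ convergence for $u$. The circle $S^1=\R/\Z$ acts freely by adding constants to $u$.

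In a polytope, any $j$ of finite mass with $\de j=\de A\in\cZ(U)$ has the form $A+\de\varphi$. Hence it belongs to a phase, which is unique up to the circle action. By this representation, $BV$ compactness, and the closure theorem, the phases with $\M(j)+\M(\de j)\le L$ form a compact set. The same follows on $M$ by using charts.

Let $U$ be a polytope and let $Z\subset\cZ(U)$ be compact, with bounded mass. Let $\widetilde Z$ be the set of phases with $\de j\in Z$ and $\M(j)\le L'$, for a large $L'$. The fibers of $\widetilde Z/S^1\to Z$ are nonempty, compact, and convex. By the Vietoris-Begle theorem~\cite{Begle}, this map is an isomorphism in cohomology. We define $\lambda\in H^2(Z)$ to correspond to the Euler class of $\widetilde Z\to\widetilde Z/S^1$. It does not depend on $L'$, and it is preserved by restriction to smaller domains. On $M$ we define $\lambda$ by restriction to any coordinate cube. It takes the value $\pm1$ on a two-parameter family of parallel segments that sweeps out a cube once (take $N=1$ in the proof of Corollary~\ref{cor:crude}). By Almgren's isomorphism, it is therefore the fundamental class, up to sign. We set
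\[
 \widehat\omega_p(U)=\inf\bigl\{L:\lambda^p\ne0\text{ on }\{T\in\cZ(U):\M(T)\le L\}\bigr\}.
\]
Proposition~\ref{prop:continuous} will show that $\widehat\omega_p(M)=\omega_p(M)$.

A \emph{family} on $U$ over a compact free $S^1$-space $X$ is an equivariant continuous map from $X$ to the phases on $U$, with $\M(j)+\M(\de j)$ bounded. The corresponding cycles pull $\lambda$ back to the Euler class of $X\to X/S^1$.

\subsection{Two topological lemmas}

We will use the usual cup product principle: if $\lambda^{q_i}$ vanishes on the compact set $B_i$ for each $i$, then $\lambda^{\sum q_i}$ vanishes on $\bigcup B_i$. We also need a variant of Begle's theorem and the covering device of Ostrand~\cite{Ostrand}.

\begin{lemma}\label{lem:begle}
Let $E_0\subset\dots\subset E_m$ be compact metrizable spaces, and let $\pi:E_m\to Y$ be a continuous map to a metrizable space with $\pi(E_0)=Y$. Suppose that the inclusion of every fiber of $E_i$ into the corresponding fiber of $E_{i+1}$ is null-homotopic. Then $\pi^*$ is injective on $H^m(Y)$.
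\end{lemma}

\begin{proof}
Let $\mathcal K_i$ be the cone of $\F_Y\to R(\pi|_{E_i})_*\F$. The stalks of its cohomology sheaves are the reduced cohomology groups of the fibers, so $\mathcal K_{i+1}\to\mathcal K_i$ vanishes on these sheaves. Hence this map raises the Leray filtration of $H^{m-1}(Y;\mathcal K_{i+1})$, which has $m$ steps. Thus $H^{m-1}(Y;\mathcal K_m)\to H^{m-1}(Y;\mathcal K_0)$ is zero. The kernel of $\pi^*$ is the image of the connecting map $H^{m-1}(Y;\mathcal K_m)\to H^m(Y)$, which factors through this zero map.
\end{proof}

\begin{lemma}\label{lem:ostrand}
Let $\mathcal W\subset\R^m$ be compact, let $n\geq1$, and let $r>0$. There are sets $O_1,\dots,O_n\subset\mathcal W$, each a finite disjoint union of compact pieces of diameter at most $r\sqrt m$, such that every point of $\mathcal W$ lies in all but at most $m$ of them.
\end{lemma}

\begin{proof}
Let $O_i$ consist of the points all of whose coordinates are at distance at least $r/2n$ from $r(\Z+i/n)$. Each coordinate excludes at most one $i$.
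\end{proof}

\subsection{Towers}

Let $S_N$ be the unit sphere in the space of complex polynomials of degree at most $N$, and let $\lambda_0$ be the Euler class of $S_N\to\CP^N$. For $P\in S_N$, let $f(P)$ be the number of roots of $P$ in the closed unit disk, counted with multiplicity. The function $f$ is upper semicontinuous.

\begin{definition}
An \emph{$N$-tower} is a compact metrizable $S^1$-space $X$ with an equivariant map $\pi:X\to S_N$ such that $\lambda_0^N\neq0$ on $X/S^1$. We also write $f$ for $f\circ\pi$.
\end{definition}

The cycles of a family over an $N$-tower form a set on which $\lambda^N\ne0$. The map $\pi$ is onto, so $f$ vanishes somewhere. The next lemma is a filtered form of the additivity of the cohomological index under joins~\cite{Givental}.

\begin{lemma}\label{lem:join}
Given $N$-towers $X_1,\dots,X_k$ with counting functions $f_1,\dots,f_k$, there is an $N$-tower $X$ with equivariant maps $X\to X_i$ such that $f_1+\dots+f_k\le f$.
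\end{lemma}

\begin{proof}
Choose disjoint closed disks with centers $z_i$ and radius $r$ inside the unit disk. Let $\delta_i(P)$ be the normalization of $P(z_i+rz)$. Then $\delta_i$ is an equivariant homeomorphism of $S_N$, and $\sum f\circ\delta_i\le f$. Take
\[
 X=\{(P,x_1,\dots,x_k):\pi_i(x_i)=\delta_i(P)\text{ for all }i\}.
\]
By induction, it suffices to show that the fiber product of two towers $X',X''$ over $S_N$ is a tower. Its quotient is the preimage of the diagonal of $\CP^N\times\CP^N$ in $X'/S^1\times X''/S^1$. The dual class $\Delta=\sum_i\lambda_0^i\times\lambda_0^{N-i}$ is supported on the diagonal. If $\lambda_0^N\times1$ vanished on the preimage, then $(\lambda_0^N\times1)\Delta=\lambda_0^N\times\lambda_0^N$ would vanish on $X'/S^1\times X''/S^1$. This contradicts the K\"unneth formula.
\end{proof}

We call $X$ the \emph{join} of the $X_i$. The following lemma will extract a tower from a single sweepout.

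\begin{lemma}\label{lem:ladder}
Let $\widetilde Z$ be a compact metrizable free $S^1$-space with quotient $Z$ and Euler class $\lambda$. Suppose that $\lambda^p\ne0$ and $N\le p$. Let $Z_0\subset\dots\subset Z_N\subset Z$ be compact, with preimages $\widetilde Z_l$. Suppose that there are classes $\gamma_l\in H_c^{2(p-l)}(\operatorname{int}Z_l)$ such that extension by zero sends $\gamma_0$ to $\lambda^p$ and $\gamma_{l-1}$ to $\lambda\gamma_l$. Then
\[
 X=\bigcup_{l=0}^N\widetilde Z_l\times\{P\in S_N:z^l\text{ divides }P\}
\]
is an $N$-tower.
\end{lemma}

\begin{proof}
The space $X/S^1$ is a circle bundle with Euler class $\pm(\lambda-\lambda_0)$ over $\Gamma=\bigcup_lZ_l\times\CP^{N-l}$. By the Gysin sequence, we must show that $\lambda_0^N$ is not a multiple of $\lambda-\lambda_0$ in $H^*(\Gamma)$.

For $\beta\in H^*(\Gamma)$, let $\beta_l\in H^*(Z_l)$ be the coefficient of $\lambda_0^{N-l}$ in its restriction to $Z_l\times\CP^{N-l}$. Choose a linear functional $\ell$ on $H^{2p}(Z)$ with $\ell(\lambda^p)=1$, and put
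\[
 \ell'(\beta)=\sum_{l=0}^N\ell(\beta_l\gamma_l),\qquad\beta\in H^{2N}(\Gamma).
\]
Then $\ell'(\lambda_0^N)=1$. If $\alpha$ has degree $2N-2$, then $\alpha_0=0$. Moreover $(\lambda_0\alpha)_l=\alpha_{l+1}|_{Z_l}$ for $l<N$, and $(\lambda_0\alpha)_N=0$. Therefore
\[
 \ell'(\lambda_0\alpha)=\sum_{l<N}\ell(\alpha_{l+1}\gamma_l)=\sum_{l<N}\ell(\lambda\alpha_{l+1}\gamma_{l+1})=\ell'(\lambda\alpha).\qedhere
\]
\end{proof}

\section{Gluing along walls}

A \emph{tiling} of a polytope $U$ is a finite decomposition, up to boundaries, into open convex polytopes $U_i$. A tiling of $M$ is obtained by tiling each simplex of a smooth triangulation whose simplices are $2$-bi-Lipschitz to Euclidean ones. The \emph{walls} are $Y=U\setminus\bigcup U_i$. We divide $\overline Y$ into $n$ closed convex polygons $\sigma$ of diameter at most $r$, none of which meets the relative interior of another.

Let $\xi_i=(j_i,u_i)$ be phases on the tiles, and let $\nu$ be a measure on $\de U$. A \emph{completion} with boundary $\nu$ is a real one-current $R$ supported in $\overline U$ such that $R=\de j_i$ in each $U_i$, and $\de R=\nu$ in $\R^3$. If $U=M$, we require instead that $R$ be a boundary, and we put $\nu=0$. For a single phase $\xi$ on $U$, let $\M_\nu(\xi)$ be the least mass of a completion with boundary $\nu$.

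\begin{proposition}\label{prop:glue}
Let $X$ be an $N$-tower with a family $\xi_i$ on each tile, and let $d,s\geq0$. Suppose that at every point of $X$ the $\xi_i$ have a completion with boundary $\nu$ and mass at most $d+sf$. Then there are an $N$-tower $X'$, mapping to $X$ over $S_N$, and a family $\xi$ on $U$ over $X'$, such that $\xi=\xi_i$ in $U_i$ and
\[
 \M_\nu(\xi)\le d+sf+c_0\,r(n+N).
\]
Here $c_0$ is universal. For a fixed tiling, the last term can be made $O(\sqrt N)$.
\end{proposition}

\begin{proof}
The last assertion follows by taking $r=N^{-1/2}$ and $n=O(N)$.

\emph{Step 1: real data.} Let $V_\sigma$ be the closed set of points of $\overline U$ at least as close to $\sigma$ as to every other polygon. It meets the relative interior of no other polygon. Let $X_1$ consist of the triples $(x,j,(R_\sigma))$ such that:
\begin{itemize}
\item $R_\sigma$ is a real one-current supported in $V_\sigma$, and $\sum\M(R_\sigma)\le d+sf(x)$;
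\item $R=\sum R_\sigma$ is a completion of the $\xi_i(x)$ with boundary $\nu$;
\item $j$ is a real two-current in $U$ with $\de j=R$ in $U$, $j=j_i(x)$ in $U_i$, and $\M(j)\le c_1$.
\end{itemize}
For large $c_1$, such a triple exists over every $x$. Indeed, write a given completion as $R=\de k$ in $U$, with $\M(k)$ bounded. In each tile $k-j_i=\de\psi_i$, where $\psi_i$ has mean zero and bounded $BV$ norm. Take $j=k-\de\sum\psi_i\one_{U_i}$. The space $X_1$ is compact, since $f$ is upper semicontinuous, and its fibers over $X$ are convex. By the Vietoris-Begle theorem, $X_1$ is an $N$-tower.

\emph{Step 2: rounding.} Fix a point of $X_1$, and let $u=u_i$ on $U_i$. Write $j_i=A_i+\de\varphi_i$ in $U_i$, and put $A=\sum A_i$ and $\varphi=\sum\varphi_i\one_{U_i}$. The flat chain $j-A-\de\varphi$ is supported in $Y$, so it is given by a function $g_0\in L^1(Y)$. Call a function $g$ on $Y$ a \emph{rounding} if $|g|\le1$ and $g+g_0$ is integer valued. If $\de g$ has finite mass, the latter condition says that $(j+g,u)$ is a phase. Let $g_\sigma=g\one_\sigma$, and set
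\[
 e_\sigma(g)=\M(R_\sigma+\de g_\sigma),
\]
where the boundary is taken in the ambient space. Then $\M_\nu(j+g,u)\le\sum e_\sigma(g)$.

We claim that some rounding has $e_\sigma(g)\le\M(R_\sigma)+cr$ for all $\sigma$, with $c$ universal. The difference between $\de A$ and the integer rectifiable current $\sum\de j_i$ is an integral flat chain supported in $Y\cup\de U$. Hence it equals $I+\de k'$, where $I$ and $k'$ are integer rectifiable and supported in that set. On the relative interior of $\sigma$ we therefore have
\[
 R_\sigma=R=I+\de w,\qquad w=g_0+k'\in BV.
\]
On this open polygon,
\begin{equation}\label{eq:coarea}
 \int_0^1\M\bigl(I+\de\lfloor w+t\rfloor\bigr)\,dt=\M(I+\de w).
\end{equation}
Off the rectifiable set that carries $I$, this is the coarea formula. At a point of that set, the multiplicity of $I+\de\lfloor w+t\rfloor$ takes at most two consecutive integer values as $t$ varies. Its mean is the multiplicity of $I+\de w$, so the same holds for the absolute values. This proves \eqref{eq:coarea}. Take $g=\lfloor w+t\rfloor-w$ on $\sigma$, for a suitable $t$. Extension by zero adds at most the perimeter of $\sigma$ to the mass, which proves the claim.

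\emph{Step 3: contraction.} Let $E_i$ consist of the points of $X_1$ together with a rounding $g$ such that
\[
 \sum_\sigma e_\sigma(g)\le d+sf+cr(n+i).
\]
These spaces are compact when $g$ is given the $L^1$ topology, and $E_0\to X_1$ is onto. We show that each fiber of $E_i$ contracts in the fiber of $E_{i+1}$, if $c$ is a large enough universal constant.

Choose a rounding $g^*$ that minimizes every $e_\sigma$. Sweep one polygon $\sigma$ by a moving line. Let $g^t$ equal $g^*$ behind the line and $g$ ahead of it, and let $\bar g^t$ be the opposite splice. Both are roundings. Off the line, the masses of the two splices add up to those of $g$ and $g^*$. On the line, each of the four currents differs from $R_\sigma$ by a multiplicity of at most $2$. Hence
\[
 e_\sigma(g^t)+e_\sigma(\bar g^t)\le e_\sigma(g)+e_\sigma(g^*)+cr.
\]
By minimality of $g^*$, we obtain $e_\sigma(g^t)\le e_\sigma(g)+cr$. When the sweep ends, $e_\sigma$ is no larger than it was at the start. Sweeping the polygons one after another gives the contraction.

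Lemma~\ref{lem:begle}, applied to the quotients by $S^1$, shows that $X'=E_{2N}$ is an $N$-tower. We take $\xi=(j+g,u)$.
\end{proof}

\begin{corollary}\label{cor:crude}
We have $\widehat\omega_N(Q)\le cN^{2/3}$ for a universal constant $c$.
\end{corollary}

\begin{proof}
On the cube $(0,l)^3$, associate with $P\in S_N$ the phase
\[
 u=\frac1{2\pi}\arg P\Bigl(\frac{x_1+ix_2}{2l}\Bigr),
\]
with $j$ dual to $du$. This is a family over $S_N$. Its cycle consists of at most $f(P)$ vertical segments, so $\M_0\le3lf$. Tile $Q$ by $k^3$ cubes of side $l=1/k$, where $k=\lceil N^{1/3}\rceil$, and join the corresponding towers. Proposition~\ref{prop:glue}, with the faces of the cubes as polygons, gives a family of mass at most $3N/k+c(k^3+N)/k$.
\end{proof}

\part{Removing the flux}

Throughout this part we fix $\eps\in(0,1/2)$ and put $b=1+5\eps$.

\section{The tilted Weyl constant}

\subsection{Constant and variable tilts}

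For $\theta\in\R^3$ with $|\theta|<b$, consider the lower semicontinuous functional
\[
 F_\theta(T)=\int(b+\theta\cdot\tau)\,d\|T\|.
\]
Define $w_p(\theta)$ as we defined $\widehat\omega_p(Q)$, with $F_\theta$ in place of the mass. The first two assertions below follow the subdivision argument of \cite{Guth,LMN}.

\begin{lemma}\label{lem:tilt}
The following statements hold.
\begin{enumerate}
\item[(i)] The limit $a(\theta)=\lim_pp^{-2/3}w_p(\theta)$ exists and equals the supremum over $p$. It is positive, finite, and continuous in $\theta$. Likewise $a_\F:=\lim_pp^{-2/3}\widehat\omega_p(Q)$ exists, and $a(0)=ba_\F$.
\item[(ii)] Let $\phi\geq0$ and $\vartheta$ be continuous on the closure of a cube $\Omega$, with $|\vartheta|<b$, and let $\delta>0$. For all large $q$, the class $\lambda^q$ vanishes on every compact subset of $\cZ(\Omega)$ of bounded mass on which
\[
 \int\phi\,(b+\vartheta\cdot\tau)\,d\|T\|\le\Bigl(\Bigl(\int_\Omega\phi^3a(\vartheta)^3\Bigr)^{1/3}-\delta\Bigr)q^{2/3}.
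\]
\item[(iii)] The function $G=\frac4{27}a(\cdot)^3$ is even and concave.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $Q$ into $k^3$ equal cubes. If $F_\theta(T)\le k^2L$, then $F_\theta\le L/k$ in one of them. The cup product principle and scaling give $w_{k^3q}\geq k^2w_q$. Since $w_p$ is monotone in $p$, the limit exists and equals the supremum. It is finite by Corollary~\ref{cor:crude}. It is positive because the sublevel sets shrink to a point, so that $\lambda$ vanishes on a small one. Continuity follows by comparing the integrands.

For (ii), fill most of $\Omega$ with small disjoint cubes $C_i$ on which $\phi$ and $\vartheta$ are close to constants $\phi_i$ and $\theta_i$. Choose integers $q_i$ with sum at most $q$, asymptotically proportional to $\phi_i^3a(\theta_i)^3|C_i|$. Then
\[
 \sum_i\phi_ia(\theta_i)|C_i|^{1/3}q_i^{2/3}=\Bigl(\Bigl(\sum_i\phi_i^3a(\theta_i)^3|C_i|\Bigr)^{1/3}+o(1)\Bigr)q^{2/3},
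\]
and the cup product principle applies.

Reversing orientations changes $\lambda$ to $-\lambda$, so $G$ is even. If $\psi\in C_c^1(Q)$ and $|\theta+\nabla\psi|<b$, then $T(d\psi)=0$ for every cycle, and (ii) gives
\[
 G(\theta)\geq\int_QG(\theta+\nabla\psi).
\]
If $\theta$ is a convex combination of $\theta_1$ and $\theta_2$, take for $\psi$ a fine smoothed sawtooth in the direction $\theta_1-\theta_2$, cut off near $\de Q$. This proves concavity.
\end{proof}

\subsection{A tower with penalized flux}

We now introduce a length scale $h$. An \emph{$h$-completion} of a phase $(j,u)$ on a cube $C$ is a real current supported in $\overline C$ and equal to $h^2\de j$ in $C$. We say that towers with a given property \emph{exist at small scales} if, for every $\Lambda>0$, an $N$-tower with the property exists for all sufficiently small $h$ and all $1\le N\le\Lambda h^{-3}$.

For $|\theta|\le1+\eps$, let $\mathcal A_\theta$ be the convex set of $v\in C^\infty(\R^3)$ such that $|\nabla v|\le1+2\eps$ and $v-\theta\cdot x$ has compact support. For a measure $\mu$ on $\de Q$ and $v\in\mathcal A_\theta$, put
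\[
 \mathcal L(\mu,v)=\mu(v)+\int_{\R^3\setminus Q}\bigl(G(\nabla v)-G(\theta)\bigr).
\]

\begin{proposition}\label{prop:core}
There is $\kappa=\kappa(\eps)>0$ with the following property. Let $|\theta|\le1+\eps$, and let $\mathcal V\subset\mathcal A_\theta$ be finite and nonempty. At small scales there exist towers with a family on $Q$ and with $S^1$-invariant $h$-completions $R$, whose boundaries $\mu=\de R$ are measures depending weakly continuously on the parameter, such that
\begin{equation}\label{eq:core}
 \M(R)+\kappa\M(\mu)+\max_{v\in\mathcal V}\mathcal L(\mu,v)\le G(\theta)+\eps+h^3f.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: cutting out $Q$.} Let $Q_\eta$ be the open $\eta$-neighborhood of $Q$. Fix $\eta$ with $G(0)|Q_{2\eta}\setminus Q|\le\eps/4$, and put $\eta_0=\eps\eta/(1+\eps)$. Let $\Pi$ be the map that fixes $Q$ and the complement of $Q_\eta$, and on each outward normal ray sends distance $s\le\eta$ to $(1+\eps)(s-\eta_0)_+$. It is $(1+\eps)$-Lipschitz, and on $Q_{\eta_0}$ it is the nearest point projection onto $\overline Q$. Choose $\chi\in C_c^\infty(Q_{\eta_0};[0,1])$ with $\chi=1$ on $Q$ and $|\nabla\chi|\le2/\eta_0$. Set $\kappa=\eps\eta_0/2$.

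Let $\Omega$ be a large cube containing $Q_{2\eta}$ and the supports of the functions $v-\theta\cdot x$, $v\in\mathcal V$. For a phase on $\Omega$ we write
\[
 T=h^2\de j,\qquad R=\Pi_\#(\chi T),\qquad\mu=\de R.
\]
Then $R$ is an $h$-completion of the restricted phase, and both $R$ and $\mu$ depend weakly continuously on $T$. Moreover $\M(R)\le\M(\chi T)$ and $\kappa\M(\mu)\le\eps\|T\|(Q_\eta)$.

Let $v$ belong to the convex hull of $\mathcal V$. Since $T$ is a cycle,
\[
 \int\theta\cdot\tau\,d\|T\|=T\bigl(d(v\circ\Pi)\bigr)=\mu(v)+\bigl((1-\chi)T\bigr)\bigl(d(v\circ\Pi)\bigr).
\]
The Lipschitz constant of $v\circ\Pi$ is at most $(1+2\eps)(1+\eps)\le b-\eps$. Hence
\begin{equation}\label{eq:split}
 \M(R)+\kappa\M(\mu)+\mu(v)+\int_{\Omega\setminus Q_\eta}(b+\nabla v\cdot\tau)\,d\|T\|\le F_\theta(T).
\end{equation}

Fix $\Lambda$. Choose a continuous cutoff $0\le\zeta\le1$ that vanishes on $Q_\eta$ and equals one outside $Q_{2\eta}$. Put
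\[
 I_0=a(\theta)^3|\Omega|,\qquad I(v)=\int_\Omega\zeta^3a(\nabla v)^3,\qquad\bar p=\tfrac8{27}I_0.
\]
The difference $I_0-I(v)$ is bounded independently of $\Omega$. We may therefore fix $\Omega$ so large that $\bar p>2\Lambda$ and, by Taylor's formula, for $0\le t\le\Lambda$,
\begin{equation}\label{eq:taylor}
\begin{aligned}
 I_0^{1/3}\bar p^{2/3}-I(v)^{1/3}(\bar p-t)^{2/3}
 &\le\tfrac4{27}\bigl(I_0-I(v)\bigr)+t+\tfrac\eps8\\
 &\le G(\theta)-\int_{\R^3\setminus Q}\bigl(G(\nabla v)-G(\theta)\bigr)+t+\tfrac{3\eps}8.
\end{aligned}
\end{equation}

Let $p=\lfloor\bar ph^{-3}\rfloor$. Let $\widetilde Z$ be the compact set of phases on $\Omega$ with
\begin{equation}\label{eq:level}
 F_\theta(T)\le I_0^{1/3}\bar p^{2/3}+\eps/8
\end{equation}
and with $\M(j)$ below a large constant, and put $Z=\widetilde Z/S^1$. By Lemma~\ref{lem:tilt}(i), $\lambda^p\ne0$ on $Z$. The function $\mathcal L(\mu,v)$ is continuous in $T$ and concave in $v$. A partition of unity thus gives a continuous map $z\mapsto v_z$, from $Z$ to the convex hull of $\mathcal V$, with
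\begin{equation}\label{eq:select}
 \mathcal L(\mu,v_z)\geq\max_{v\in\mathcal V}\mathcal L(\mu,v)-\eps/4.
\end{equation}

\emph{Step 2: an exterior bound adapted to the flux.} The pairs $w=(v,t)$, with $v$ in the convex hull of $\mathcal V$ and $0\le t\le\Lambda$, form a compact set $\mathcal W$ in some $\R^m$. Take $\delta>0$ small and $n$ large, independently of $h$, and put
\[
 q=\lfloor p/n\rfloor,\qquad k=k(t)=n(1-t/\bar p).
\]
Let $s_v(x_1)$ be the fraction of the integral $I(v)$ that comes from points with first coordinate less than $x_1$. Choose $\psi\in C_c((0,1);[0,1])$ with $\int\psi^3\geq1-\delta$. For $1\le i\le n$, set
\[
 \phi_i^w(x)=\zeta(x)\,\psi\bigl(k\,s_v(x_1)-i+1\bigr).
\]
These weights are supported in disjoint slabs and depend continuously on $w$. For $i\le k$ they satisfy $\int(\phi_i^w)^3a(\nabla v)^3\geq(1-\delta)I(v)/k$. Define
\[
 \Phi_i(w,z)=\int\phi_i^w(b+\nabla v\cdot\tau)\,d\|T\|-\Bigl(\int_\Omega(\phi_i^w)^3a(\nabla v)^3\Bigr)^{1/3}\Bigl(\frac{\bar p}n\Bigr)^{2/3}.
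\]
This function is lower semicontinuous. Since \eqref{eq:level} bounds $\M(T)$, it is continuous in $w$ uniformly in $z$ and $h$. By Lemma~\ref{lem:ostrand}, choose $O_1,\dots,O_n\subset\mathcal W$ such that $\Phi_i(\cdot,z)$ oscillates by at most $\delta/n$ on each piece of $O_i$. Let
\[
 B_i=\bigl\{(z,t)\in Z\times[0,\Lambda]:(v_z,t)\in O_i,\ \Phi_i\bigl((v_z,t),z\bigr)\le-2\delta/n\bigr\}.
\]
This is a finite disjoint union of compact sets, each of which projects into a set $\{\Phi_i(w_0,\cdot)\le-\delta/n\}$ for a fixed $w_0$. By Lemma~\ref{lem:tilt}(ii), $\lambda^q=0$ on $B_i$ when $h$ is small.

Suppose that $(z,t)\notin B_i$ for all $i\le k-2$. At least $k-3-m$ of these indices satisfy $(v_z,t)\in O_i$. Summing over them gives
\begin{align*}
 \int_{\Omega\setminus Q_\eta}(b+\nabla v_z\cdot\tau)\,d\|T\|
 &\geq(k-3-m)\Bigl(\frac{(1-\delta)I(v_z)}k\Bigr)^{1/3}\Bigl(\frac{\bar p}n\Bigr)^{2/3}-2\delta\\
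 &\geq I(v_z)^{1/3}(\bar p-t)^{2/3}-\eps/8,
\end{align*}
provided that $\delta$ is small and $n$ is large. Let $\mathcal E(z)$ denote the left side of \eqref{eq:core}. Combining the last estimate with \eqref{eq:split}--\eqref{eq:select}, we obtain
\begin{equation}\label{eq:good}
 \mathcal E(z)\le G(\theta)+\eps+t.
\end{equation}

\emph{Step 3: extracting the tower.} For $0\le l\le N$, let $Z_l$ be the compact set where $\mathcal E\le G(\theta)+\eps+h^3l$. Lift $\lambda^q$ to $\alpha_i\in H^{2q}(Z\times[0,\Lambda],B_i)$. Write $p-l=i_lq+r_l$ with $0\le r_l<q$. For small $h$ we have $i_l\le n$. Put
\[
 A_l=(Z\times[0,\Lambda])\setminus(B_1\cup\dots\cup B_{i_l}),\qquad
 \beta_l=\alpha_1\cdots\alpha_{i_l}\lambda^{r_l}\in H_c^{2(p-l)}(A_l).
\]
Extension by zero sends $\beta_{l-1}$ to $\lambda\beta_l$.

Let $J_l=[h^3(l-1),h^3l]\cap[0,\Lambda]$. For $t\in J_l$ and small $h$ we have $i_l\geq k(t)-2$. By \eqref{eq:good}, and since $A_l$ is open, the part of $A_l$ over $J_l$ lies in $\operatorname{int}Z_l\times J_l$. Hence $\beta_l$ defines a class in $H_c(\operatorname{int}Z_l\times J_l)$. Its restriction $\gamma_l$ to a slice does not depend on the slice. Comparing at $t=h^3(l-1)$, we see that $\gamma_{l-1}$ extends to $\lambda\gamma_l$. Also $\gamma_0$ extends to $\lambda^p$.

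Lemma~\ref{lem:ladder} now gives an $N$-tower. On its $l$-th part we have $f\geq l$, so \eqref{eq:core} holds. The required family is the restriction of the phases to $Q$.
\end{proof}

\section{Towers with prescribed flux}

\subsection{The cost of a constant current}

Let $J\in\R^3$. For a phase on a box $C$, let $\M_J^h$ be the least mass of an $h$-completion with boundary $\de(J\one_C)$. The intrinsic and Euclidean distances on the boundary of a cube are comparable. Hence, for a cube $C$,
\begin{equation}\label{eq:changeJ}
 \M^h_{J'}\le\M^h_J+c|J-J'|\,|C|.
\end{equation}

\begin{definition}
Let $D(J)\in[0,\infty]$ be the infimum of the numbers $d$ such that, at small scales, there exist towers with a family on $Q$ satisfying $\M_J^h\le d+h^3f$.
\end{definition}

By scaling, the corresponding infimum for any cube $C$ is $|C|D(J)$. Note that the error term in Proposition~\ref{prop:glue}, multiplied by $h^2$, tends to zero at small scales.

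\begin{lemma}\label{lem:assemble}
Let a cube $\Omega$ be tiled by finitely many cubes $C$, and let $\delta>0$. Suppose that at small scales there exist towers with a family on each $C$, having at every point $h$-completions $R_C$ such that $\nu=\sum\de R_C-\de(J\one_\Omega)$ is a measure and
\[
 \sum_C\M(R_C)+\Fill(\nu)+\delta\M(\nu)\le d+h^3f.
\]
Then $|\Omega|D(J)\le d$.
\end{lemma}

\begin{proof}
The measure $\nu$ is supported on the faces of the cubes. Choose a finite set in these faces that is $\delta/2$-dense for their intrinsic distance. Move $\nu$ along the faces to this set, and then fill it optimally along straight segments. The total mass is at most $\Fill(\nu)+\delta\M(\nu)$. Refine the tiling by finitely many planes, chosen once and for all, that contain all the possible segments. Subtracting the filling from $\sum R_C$ gives a completion for the refined tiling, and Proposition~\ref{prop:glue} applies.
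\end{proof}

\begin{lemma}\label{lem:finite}
The function $D$ is finite and $1$-Lipschitz.
\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:core} with $\theta=0$ and $\mathcal V=\{0\}$. The measure $\de R$ can be filled inside $\de Q$ with mass at most $c\M(R)$. Hence $\M_0^h\le c'(G(0)+1+h^3f)$ for a universal $c'$. At the scale $h'=c'h$ this reads
\[
 \M_0^{h'}\le c'^3(G(0)+1)+h'^3f,
\]
so $D(0)<\infty$. Since $\Fill(\de((J-J')\one_Q))\le|J-J'|$, Lemma~\ref{lem:assemble} with one cube and $\delta\to0$ gives $D(J')\le D(J)+|J-J'|$.
\end{proof}

\subsection{Currents that depend on a parameter}

A \emph{step field} is a finite linear combination, with coefficients in $\R^3$, of indicator functions of dyadic cubes disjoint from $Q$.

\begin{lemma}\label{lem:switch}
Let $\mathcal K$ be the convex hull of finitely many step fields supported in a cube $\Omega\supset Q$ with integer vertices, and let $J\in\R^3$. There is a tiling of $\Omega\setminus Q$ by cubes $C$, on which every $K\in\mathcal K$ has a constant value $K(C)$, with the following property. At small scales there exist towers $X$ with families $\xi_C$ over $X\times\mathcal K$ such that
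\[
 \sum_C\M^h_{J+K(C)}\bigl(\xi_C(x,K)\bigr)\le\int_{\Omega\setminus Q}D(J+K)+\eps+h^3f(x).
\]
\end{lemma}

\begin{proof}
Let $\delta\in(0,1)$, and let $J_1,\dots,J_k$ be $\delta$-dense in the set of values of the fields $J+K$. Given a cube $C$, place $k$ copies of it in a row. On the $i$-th copy, take a tower with
\[
 \M^h_{J_i}\le(D(J_i)+\delta)|C|+h^3f_i.
\]
Join these towers, and let $f_C$ be the counting function of the join. By \eqref{eq:changeJ} and Proposition~\ref{prop:glue}, we obtain a family on the whole row that agrees with the given ones in the copies and satisfies $\M_0^h\le c'|C|+h^3f_C$. Here $c'$ depends only on $J_1,\dots,J_k$.

Slide a window congruent to $C$ along the row. Restricting to the window gives a family $\xi_C(s)$ on $C$ that is continuous in $s\in[1,k]$. For $s=i$ it is the given family with current $J_i$. For every $s$ it satisfies $\M_0^h\le c'|C|+h^3f_C$, since a completion can be pushed onto the window by the nearest point projection.

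Let $m=\dim\mathcal K$, and let $n$ be large. By Lemma~\ref{lem:ostrand}, choose $O_1,\dots,O_n\subset\mathcal K$ whose pieces have diameter at most $\delta$ in $L^\infty$. Tile $\Omega\setminus Q$ by equal cubes on which all $K$ are constant, and divide them into $n$ classes of equal volume. For $C$ in class $i$, choose a continuous function $s_C:\mathcal K\to[1,k]$ that is a constant integer on each piece of $O_i$, with $|J_{s_C(K)}-J-K(C)|\le2\delta$ there. Join the towers of all the cubes, and use the family $\xi_C(s_C(K))$ on $C$.

Fix $K$. If $C$ is in a class $i$ with $K\in O_i$, then \eqref{eq:changeJ} and Lemma~\ref{lem:finite} bound its term in the sum by $(D(J+K(C))+c\delta)|C|+h^3f_C$. The other cubes have total volume at most $m|\Omega|/n$. Each of them contributes at most $c''|C|+h^3f_C$, with $c''$ independent of $n$. Choose first $\delta$ and then $n$.
\end{proof}

\subsection{The return current}

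Define
\[
 H(\theta)=G(\theta)-\eps|\theta|^2,\qquad W(J)=\max_{|\theta|\le1+\eps}\bigl(H(\theta)-\theta\cdot J\bigr).
\]
The function $W$ is convex and Lipschitz, $W(0)=G(0)$, and $W(J)\geq(1+\eps)|J|-c$. Fix $J$, let $\theta$ attain the maximum, and put $J'=J+2\eps\theta$. For a measure $\mu$ on $\de Q$ with $\mu(1)=0$ and a step field $K$, set
\[
 \mathcal C(\mu,K)=\int\bigl(W(J+K)-W(J)\bigr)+(1+\eps)\Fill\bigl(\mu-\de(J'\one_Q)+\de K\bigr).
\]
This is the price of returning the flux $\mu$ by means of $K$. The next lemma bounds it by the penalty in \eqref{eq:core}.

\begin{lemma}\label{lem:return}
For every $\delta>0$ there are a finite set $\mathcal V\subset\mathcal A_\theta$ and a finite set $\mathcal K_0$ of step fields such that, for all $\mu$,
\begin{equation}\label{eq:return}
 \min_{K\in\mathcal K_0}\mathcal C(\mu,K)\le\max_{v\in\mathcal V}\mathcal L(\mu,v)-\theta\cdot J'+\delta\bigl(1+\M(\mu)\bigr).
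\end{equation}
\end{lemma}

\begin{proof}
First fix $\mu$. Write $(1+\eps)\Fill$ as a maximum over the compact convex set of $(1+\eps)$-Lipschitz functions $v$ on $\R^3$ with $v(0)=0$. The resulting expression is convex in $K$, and affine and continuous in $v$. By the minimax theorem~\cite{Fan}, we may exchange this maximum with the infimum over $K$. For $|y|\le1+\eps$, concavity of $H$ gives
\[
 \inf_{K\in\R^3}\bigl(W(J+K)-W(J)+K\cdot y\bigr)=H(y)-y\cdot J-W(J)=:-e(y).
\]
Since $G$ is concave and $\theta$ is a maximizer, $e(\theta)=0$ and $e(y)\geq\eps|y-\theta|^2$. Step fields are dense in $L^1(\R^3\setminus Q)$, so
\begin{equation}\label{eq:dual}
 \inf_K\mathcal C(\mu,K)=\max_v\Bigl[\mu(v)-\int_QJ'\cdot\nabla v-\int_{\R^3\setminus Q}e(\nabla v)\Bigr].
\end{equation}

Let $v$ be a maximizer and put $\psi=v-\theta\cdot x$. Then $\psi$ is Lipschitz and $\nabla\psi\in L^2(\R^3)$. By the Sobolev inequality, $\psi$ has a limit at infinity, which we subtract. The truncation $\operatorname{sign}(\psi)(|\psi|-s)_+$ has compact support, and its gradient is almost everywhere either $\nabla\psi$ or zero. Replacing $\psi$ by it does not increase the last integral in \eqref{eq:dual}, and changes the other terms by $O(s)$. After mollification, we see that the maximum is approached by functions in $\mathcal A_\theta$ with $|\nabla v|\le1+\eps$.

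For such functions, we use $\int_{\R^3}(\nabla v-\theta)=0$ and
\[
 -e(y)=G(y)-G(\theta)-\eps|y-\theta|^2-J'\cdot(y-\theta).
\]
They show that the bracket in \eqref{eq:dual} is at most $\mathcal L(\mu,v)-\theta\cdot J'$. Thus
\[
 \inf_K\mathcal C(\mu,K)\le\sup_{v\in\mathcal A_\theta}\mathcal L(\mu,v)-\theta\cdot J'.
\]
Both $\mathcal C(\cdot,K)$ and $\mathcal L(\cdot,v)$ are weakly continuous on bounded sets of measures. By compactness, for every $L$ there are finite sets for which \eqref{eq:return} holds whenever $\M(\mu)\le L$.

It remains to treat large $\mu$. Every $(1+\eps)$-Lipschitz function on $\overline Q$ is a uniform limit of restrictions of elements of $\mathcal A_\theta$. Indeed, define it to be $\theta\cdot x$ outside a large ball, extend it with Lipschitz constant $1+2\eps$, and mollify. Hence a finite set $\mathcal V_0\subset\mathcal A_\theta$ satisfies
\[
 \max_{v\in\mathcal V_0}\mathcal L(\mu,v)\geq(1+\eps)\Fill(\mu)-\tfrac\delta2\M(\mu)-c'\geq\mathcal C(\mu,0)-\tfrac\delta2\M(\mu)-c''
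\]
for all $\mu$. So \eqref{eq:return} holds with $\mathcal V_0$ and $K=0$ once $\M(\mu)$ exceeds some $L$. Take the union of the two choices.
\end{proof}

\subsection{Comparison of the two prices}

\begin{proposition}\label{prop:compare}
We have $D\le W+9\eps$ on $\R^3$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:finite} and the growth of $W$, the function $D-W$ attains its maximum at some $J$. Then
\begin{equation}\label{eq:touch}
 D(J+K)\le D(J)+W(J+K)-W(J)\qquad\text{for all }K\in\R^3.
\end{equation}
Let $\theta$ and $J'$ be as above. Apply Lemma~\ref{lem:return} with $\delta=\min\{\eps,\kappa/2\}$. Let $\mathcal K$ be the convex hull of $\mathcal K_0$, and choose a cube $\Omega\supset Q$ with integer vertices that contains the supports of its elements. None of these choices depends on $\Lambda$ or $h$.

Take the tower of Proposition~\ref{prop:core} for $\mathcal V$, with counting function $f_1$. Since $\mathcal C$ is continuous in $\mu$ and convex in $K$, there is a continuous invariant function $K$ from this tower to $\mathcal K$ with $\mathcal C(\mu,K)\le\min_{\mathcal K_0}\mathcal C(\mu,\cdot)+\eps$. We have $G(\theta)-\theta\cdot J'=W(J)-\eps|\theta|^2$. Therefore \eqref{eq:core} and \eqref{eq:return} give
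\begin{equation}\label{eq:paid}
 \M(R)+\tfrac\kappa2\M(\mu)+\mathcal C(\mu,K)\le W(J)+3\eps+h^3f_1.
\end{equation}

Join this tower with the one from Lemma~\ref{lem:switch}, whose counting function we call $f_2$. Evaluate the exterior families at the field $K$ just chosen. By \eqref{eq:touch}, they have $h$-completions $R_C$ with boundaries $\de((J+K(C))\one_C)$ such that
\begin{equation}\label{eq:ext}
 \sum_C\M(R_C)\le(|\Omega|-1)D(J)+\int\bigl(W(J+K)-W(J)\bigr)+\eps+h^3f_2.
\end{equation}
The remaining boundary is
\[
 \nu=\de R+\sum_C\de R_C-\de(J\one_\Omega)=\mu-\de(J\one_Q)+\de K.
\]
Since $|J'-J|\le3\eps$, we have
\[
 \Fill(\nu)\le\Fill\bigl(\mu-\de(J'\one_Q)+\de K\bigr)+3\eps.
\]
Also $\delta'\M(\nu)\le\frac\kappa2\M(\mu)+\eps$ for a small $\delta'>0$ depending only on $\eps$, $J$, and $\mathcal K$. Adding \eqref{eq:paid} and \eqref{eq:ext}, we obtain
\[
 \M(R)+\sum_C\M(R_C)+\Fill(\nu)+\delta'\M(\nu)\le(|\Omega|-1)D(J)+W(J)+9\eps+h^3f.
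\]
Lemma~\ref{lem:assemble} yields $|\Omega|D(J)\le(|\Omega|-1)D(J)+W(J)+9\eps$. Thus the maximum of $D-W$ is at most $9\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
The function $D$ does not depend on $\eps$, while $W(0)=\frac4{27}(1+5\eps)^3a_\F^3$. Letting $\eps\to0$ in Proposition~\ref{prop:compare} gives
\begin{equation}\label{eq:D0}
 D(0)\le\tfrac4{27}a_\F^3.
\end{equation}
Take $N=p$, and choose $h$ so that $h^3p=\frac8{27}a_\F^3$. Since $f\le p$, we obtain a family over a $p$-tower with
\[
 \M_0\le h^{-2}\bigl(\tfrac49a_\F^3+o(1)\bigr)=(a_\F+o(1))p^{2/3}.\qedhere
\]
\end{proof}

\part{The Weyl law}

\section{Continuous sweepouts}

We use the following result of Guth-Liokumovich~\cite[Proposition 2.7]{GL}, which holds for integer coefficients. Given $m$ and $\delta>0$, there are $c,\eps_0>0$ with the following property. Suppose that cycles in $M$ are assigned to the vertices of an $m$-dimensional cubical complex, and that adjacent values are at flat distance less than $\eps'<\eps_0$. Then the assignment extends to the vertices of a subdivision. Each new value is within flat distance $c\eps'$ of the old values on any cell containing it, and its mass exceeds the largest of their masses by at most $c\eps'$. On each cell of the subdivision, the values agree outside finitely many disjoint balls whose radii sum to less than $\delta$.

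\begin{proposition}\label{prop:continuous}
For every $p$ we have $\omega_p(M)=\widehat\omega_p(M)$.
\end{proposition}

\begin{proof}
The inequality $\widehat\omega_p\le\omega_p$ is immediate. Let $L>\widehat\omega_p(M)$. The class $\lambda^p$ on $\{\M\le L+1\}$ comes from the nerve of a fixed finite cover. Take a much finer finite cover of $\{\M\le L\}$, let $X$ be the $2p$-skeleton of its nerve, and assign to each vertex a cycle in the corresponding set. Any continuous map $X\to\{\M\le L+1\}$ that stays close enough, on each simplex, to the values at its vertices pulls $\lambda^p$ back to a nonzero class. The required closeness does not depend on the finer cover.

Pass to the cubical subdivision of $X$, giving each new vertex the value at a vertex of its simplex, and apply the result just quoted. We extend the resulting family cell by cell. Suppose that it is defined on the boundary of a cell, that it has mass at most $L+1$, and that its members agree outside finitely many balls of small total radius.

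Grow these balls as in the construction of Jerrard~\cite{Jerrard} and Sandier~\cite{Sandier}. That is, multiply the radii by $e^s$ for $0\le s\le S$, and whenever two balls meet, replace them by a ball that contains both and whose radius is the sum of their radii. Let $r_i(s)$ be the radii, and let $b_i(s)$ be the slices of the common part of the cycles by the boundary spheres. The coarea inequality gives
\[
 \int_0^S\sum_ir_i(s)\M(b_i(s))\,ds\le L+1.
\]
Fix $s$ for which the sum is at most $2(L+1)/S$. Shrink the content of each ball radially to its center, joining its endpoints to $b_i(s)$ by radial segments. This contracts the family to a single cycle, and it increases mass by at most $2(L+1)/S$. It preserves the absence of concentration: contents shrunk by a small factor have small total mass, and the other rescalings are uniformly bi-Lipschitz.

In each of the $2p$ steps, the total radius grows by a factor depending only on $p$ and $S$. Choose $S$ large, then $\delta$ small, and then the cover fine. The extension stays as close as we wish to the original values, and its mass is as close as we wish to being at most $L$. Hence $\omega_p(M)\le L$.
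\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:continuous}, we may work with $\widehat\omega_p(M)$. Put $V=\Vol(M)$ and fix a small $\delta>0$.

For the lower bound, fill all but a fraction $\delta$ of $M$ with disjoint coordinate cubes that are $(1+\delta)$-bi-Lipschitz to Euclidean cubes $C_i$. Choose integers $p_i$ with sum at most $p$, asymptotically proportional to $|C_i|$. The cup product principle gives
\[
 \widehat\omega_p(M)\geq(1+\delta)^{-1}\sum_i|C_i|^{1/3}\,\widehat\omega_{p_i}(Q).
\]
Letting $p\to\infty$ and then $\delta\to0$, we obtain $\liminf p^{-2/3}\widehat\omega_p(M)\geq a_\F V^{1/3}$.

For the upper bound, take a smooth triangulation of $M$ whose simplices are $(1+\delta)$-bi-Lipschitz to Euclidean simplices. Cover each Euclidean simplex $\Delta$ by cubes $C$ of a fine grid, with total volume at most $(1+\delta)|\Delta|$. The nonempty convex sets $C\cap\Delta$ give a tiling of $M$.

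Take $N=p$, and choose $h$ so that $h^3p=\frac8{27}a_\F^3V$. For large $p$, by \eqref{eq:D0}, each cube carries a family over a $p$-tower with
\[
 \M_0^h\le\bigl(\tfrac4{27}a_\F^3+\delta\bigr)|C|+h^3f_C.
\]
Join these towers, and restrict each family to $C\cap\Delta$. Push its completion onto the closure of $C\cap\Delta$ by the nearest point projection. This does not increase mass and does not change the current inside the tile. Each resulting cycle is supported in a convex set, so their sum is a boundary in $M$. Proposition~\ref{prop:glue} now gives a family on $M$ over a $p$-tower, and hence
\begin{align*}
 \widehat\omega_p(M)&\le h^{-2}\Bigl(\tfrac4{27}a_\F^3V+h^3p+O(\delta)\Bigr)+O(\sqrt p)\\
 &=\bigl(a_\F V^{1/3}+O(\delta)\bigr)p^{2/3}+O(\sqrt p).
\end{align*}
The constants in $O(\delta)$ depend only on $V$ and $a_\F$. Letting $p\to\infty$ and then $\delta\to0$ completes the proof.
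\end{proof}

\end{document}
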